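# Universality of unambiguous Büchi automata is NSPACE(log² n)-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexity of universality, inclusion and equivalence for unambiguous Büchi automata. All three problems are complete for NSPACE(log² n) under logarithmic-space reductions. The same holds for $k$-ambiguous automata for every fixed $k$. In particular, the problems can be solved in time $n^{O(\log n)}$, and this is optimal under the Exponential Time Hypothesis. Unconditionally, the shortest ultimately periodic counterexample to universality has worst-case length $n^{\Theta(\log n)}$.

## 1. Introduction

A Büchi automaton is *$k$-ambiguous* if every infinite word has at most $k$ accepting runs. It is *unambiguous*, or a UBA, if it is 1-ambiguous. It is *universal* if it accepts every infinite word.

### Previous results

For arbitrary Büchi automata, universality and inclusion are PSPACE-complete [17]. On finite words, they are in P for $k$-ambiguous automata with $k$ fixed, by Stearns and Hunt [18].

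On infinite words, polynomial-time algorithms are known for two subclasses of UBAs. Bousquet and Löding [5] treat strongly unambiguous automata, and Isaak and Löding [12] treat unambiguous safety and reachability automata. Baier, Kiefer, Klein, Müller and Worrell [2] show that one can decide in NC whether a UBA accepts *almost* all words.

The complexity of universality for general UBAs is described as a long-standing open problem in [2]; see also [14]. Universality, inclusion and equivalence are all still listed as open in 2026 [3]. To my knowledge, the best upper bound was PSPACE, and no hardness result gave evidence against membership in P.

### New results

**Theorem 1.** *Fix $k\ge1$. Each of the following problems is complete for $\mathrm{NSPACE}(\log^2 n)$ under logspace many-one reductions:*

1. *universality of a $k$-ambiguous Büchi automaton;*
2. *inclusion $L(\mathcal K)\subseteq L(\mathcal B)$, where $\mathcal K$ is an arbitrary Büchi automaton and $\mathcal B$ is $k$-ambiguous;*
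3. *equivalence of two $k$-ambiguous Büchi automata.*

*Hardness holds already for unambiguous automata over a two-letter alphabet.*

**Corollary 2.** *These problems can be solved in time $n^{O(\log n)}$, and also in deterministic space $O(\log^4 n)$. They are neither in NL nor PSPACE-hard under logspace reductions. They are in P if and only if $\mathrm{NSPACE}(\log^2 n)\subseteq\mathrm P$. Under the Exponential Time Hypothesis (ETH), they have no $n^{o(\log n)}$-time algorithm.*

**Theorem 3.** *Fix $k$. Every non-universal $k$-ambiguous Büchi automaton with $n$ states rejects a word $uv^\omega$ with $|u|<(n+1)^k$ and $|v|\le n^{O(\log n)}$. For infinitely many $n$, there is a non-universal $n$-state UBA over two letters such that every rejected word $uv^\omega$ has $|v|\ge n^{\Omega(\log n)}$.*

### Ideas and credit

A related use of finite ambiguity is that of Feng, Li, Turrini, Vardi and Zhang [8]; see also Rabinovich [16]. Under finite ambiguity, the run DAG can be taken to be codeterministic. It then has at most $n$ infinite branches, and a word is rejected exactly when all of them eventually stop visiting accepting states. In [8] this yields an exponential-size complement automaton.

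We certify non-universality using loops on a periodic word, which resemble these branches. We show that $O(\log n)$ loops suffice to prevent acceptance on all the others (Lemma 6). The counting argument resembles Yannakakis's bound for clique versus independent set [20]. What remains is linear algebra in polynomial dimension, using averaged transition matrices as in [2, 13].

For the lower bound, $O(\log n)$ deterministic observers each watch $O(\log n)$ bits of a work tape of size $\log^2 n$. If there are infinitely many errors, they elect a unique observer to report them. The device of giving each pair its own order of tests, at constant average cost, is inspired by Pabbaraju's unambiguous DNFs [15]. No theorem of [8] or [15] is used as a black box.

## 2. Preliminaries

A Büchi automaton is a tuple $\mathcal A=(Q,\Sigma,\Delta,I,F)$ with $\Sigma\neq\emptyset$, transitions $\Delta\subseteq Q\times\Sigma\times Q$, initial states $I$, and accepting transitions $F\subseteq\Delta$. An infinite path is *accepting* if it uses $F$ infinitely often. A *run* is an infinite path starting in $I$.

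State-based and transition-based acceptance are interconvertible in logspace, preserving the number of accepting runs. For fixed $k$, a product of $k+1$ copies tests $k$-ambiguity in NL, so it does not matter whether this property is promised or checked. In complexity bounds, $n$ is the input length.

Let $\delta(u)$ be the set of states reachable from $I$ on the finite word $u$. A *loop at $p$* is a possibly empty path from $p$ to $p$. It is *accepting* if it contains an accepting transition, and *quiet* otherwise.

We use the following published facts.

- **(F1)** A non-universal Büchi automaton rejects some word $uv^\omega$ with $v$ nonempty [6].
- **(F2)** $\mathrm{NSPACE}(\log^2 n)$ is closed under complement [10, 19]. A machine for this class can therefore call a subroutine in the class, with $O(\log^2 n)$-bit arguments, by guessing and verifying the answer.
- **(F3)** Powers with unary exponent, determinants and ranks of integer matrices are computable in $\mathrm{NC}^2$, hence in deterministic space $O(\log^2 n)$ [4, 7, 9]. The same follows for solvability of linear systems over $\mathbb Q$.
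- **(F4)** Suppose that a finite set of $n\times n$ nonnegative integer matrices has joint spectral radius at most 1 and that some product of them is zero. Then some product of at most $n^5$ of them is zero [13]. This is needed only for Theorem 3.

We also need two routine logspace constructions.

**Lemma 4.** *Consider an automaton with $m$ states and transition sets $E_0,E_1,\dots,E_t$, where $t\ge1$. There is a Büchi automaton with $m(t+1)$ states whose accepting runs on each word correspond bijectively to the original runs that use $E_0$ finitely often and each of $E_1,\dots,E_t$ infinitely often.*

*Proof.* Add a mode in $\{0,\dots,t\}$, initially 0 or 1. In mode 0 the automaton may remain in mode 0, or switch to mode 1 on an $E_0$-transition. In mode $i\ge1$, transitions of $E_0$ are forbidden, and the mode advances cyclically within $1,\dots,t$ exactly on $E_i$-transitions. These advancing transitions are accepting.

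An accepting run must leave mode 0 on the last $E_0$-transition, or start in mode 1 if there is none. Its modes are therefore uniquely determined. ∎

**Lemma 5.** *Given a Büchi automaton $\mathcal K$ and a $k$-ambiguous automaton $\mathcal B$, one can construct in logspace a $k$-ambiguous automaton $\mathcal A$ over $\{0,1\}$ that is universal if and only if $L(\mathcal K)\subseteq L(\mathcal B)$. If $\mathcal A$ rejects $uv^\omega$, then $L(\mathcal K)\setminus L(\mathcal B)$ contains a word with eventual period $|v|$.*

*Proof.* First use as alphabet the transition set $\Delta$ of $\mathcal K$, which we may assume is nonempty. Consider three pairwise disjoint subsets of $\Delta^\omega$:

- the sequences that are not runs of $\mathcal K$;
- the non-accepting runs of $\mathcal K$;
- the accepting runs of $\mathcal K$ whose label is in $L(\mathcal B)$.

A deterministic automaton with an error sink checks whether the input is a run. Lemma 4 thus gives UBAs for the first two sets and, after a product with $\mathcal B$, a $k$-ambiguous automaton for the third. Their disjoint union is $k$-ambiguous. It rejects exactly the accepting runs of $\mathcal K$ with label outside $L(\mathcal B)$.

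Now fix a surjection $\{0,1\}^b\to\Delta$ with $b=\lceil\log_2(|\Delta|+1)\rceil$, and decode the input deterministically in blocks of $b$ bits. This preserves $k$-ambiguity and universality. The decoding of $uv^\omega$ has eventual period $|v|$. ∎

## 3. The upper bound

Fix $k$ and a $k$-ambiguous automaton $\mathcal A$. Delete all states that lie on no accepting run; these can be recognised in NL. If no state remains, $\mathcal A$ is not universal. Otherwise let $n=|Q|$.

Let $M(s)_{pq}$ be the number of paths from $p$ to $q$ labelled $s$. All these paths extend to accepting runs by a common prefix and a common suffix. Hence

$$M(s)_{pq}\le k\qquad\text{for all }s,p,q. \tag{1}$$

For $k=1$, this says that the run DAG from any single state is codeterministic.

### 3.1 Few loops suffice

For $D\subseteq Q\times Q$, define

$$S_D=\{s\in\Sigma^*:\ \text{for every }(p,p')\in D,\ s\text{ labels a quiet loop at }p\text{ and a loop at }p'\}.$$

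This is a submonoid of $\Sigma^*$, and it shrinks as $D$ grows.

A pair $(p,p')$ is *$D$-feasible* if there are $s,t\in S_D$ such that $s$ labels a path from $p$ to $p'$ and $t$ labels an accepting loop at $p'$. Otherwise $D$ *blocks* the pair. A pair blocked by $D$ is blocked by every superset of $D$. Put

$$d=k\lceil 2(k+1)\ln n\rceil+k.$$

**Lemma 6.** *For every word $u$ and every $T\subseteq\delta(u)\times Q$, some $D\subseteq T$ with $|D|\le d$ blocks all pairs in $T$.*

*Proof.* We first prove two claims.

*(a) Every pair $\tau=(p,p')\in T$ is blocked by $\{\tau\}$.*

Suppose that $s,t$ witness feasibility. Both words label quiet loops at $p$ and loops at $p'$. For each $j\ge0$, the word $u(st)^\omega$ then has the following accepting run. It reaches $p$ on $u$, follows quiet loops for $j$ rounds of $st$, and moves to $p'$ on the next $s$. From then on it loops at $p'$, using an accepting loop on each $t$.

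The first accepting transition after $u$ occurs in round $j+1$. So these runs are all distinct, contradicting $k$-ambiguity.

*(b) Among any $k+1$ distinct pairs of $T$, one is blocked by the set of the other $k$.*

Suppose that this fails for the pairs $(p_i,p_i')$, $0\le i\le k$, with feasibility witnesses $s_i,t_i$. For $j\ne i$, the words $s_j$ and $t_j$ label loops at both $p_i$ and $p_i'$. Consider the word

$$u\,s_0s_1\cdots s_k\,(t_0t_1\cdots t_k)^\omega.$$

For each $i$, it has an accepting run that is at $p_i$ after $u$ and at $p_i'$ after $us_0\cdots s_k$. The pairs are distinct, so these are $k+1$ distinct runs, a contradiction.

We now build $D$ greedily. Suppose that $m>k$ pairs of $T$ are not yet blocked. By (b) and averaging, some set of $k$ of them blocks at least

$$\binom m{k+1}\Big/\binom mk=\frac{m-k}{k+1}$$

of the others. By (a), it also blocks its own $k$ members. Adding this set to $D$ leaves at most $m(1-\frac1{k+1})$ unblocked pairs.

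Since $|T|\le n^2$, at most $k$ unblocked pairs remain after at most $\lceil2(k+1)\ln n\rceil$ rounds. Add these to $D$ and apply (a). ∎

### 3.2 The structure determined by $D$

Call $D$ *admissible* if $|D|\le d$ and $S_D$ contains a nonempty word. Fix an admissible $D$.

Write $p\leadsto q$ if some word of $S_D$ labels a path from $p$ to $q$. This is a preorder, and we call its equivalence classes simply *classes*. A class is *accepting* if some word of $S_D$ labels an accepting loop at one of its states. By concatenation, this then holds at each of its states.

For a class $C$, let $M_C(s)$ be the $C\times C$ submatrix of $M(s)$. If $s,s'\in S_D$ and a path labelled $ss'$ starts and ends in $C$, then it is also in $C$ after $s$. Hence

$$M_C(ss')=M_C(s)M_C(s')\qquad(s,s'\in S_D). \tag{2}$$

A word $s\in S_D$ *kills* $C$ if $M_C(s)=0$. By (2), a product of words of $S_D$ kills $C$ whenever one of its factors does.

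For each pair $p\leadsto q$, choose a word $s_{pq}\in S_D$ labelling a path from $p$ to $q$. Any choice is correct; Section 3.4 makes an efficient one. Let $\Gamma$ be this indexed family of $g\le n^2$ words. A class is

- *persistent* if no product of members of $\Gamma$ kills it;
- *immortal* if no word of $S_D$ kills it.

Every immortal class is persistent. Put $P=\frac1g\sum_{p\leadsto q}M(s_{pq})$, and let $P_C$ be its $C\times C$ submatrix.

**Lemma 7.**

1. *A class $C$ is persistent if and only if $\det(\mathrm{Id}-P_C)=0$.*
2. *If $C$ and $C'$ are persistent classes with $C\leadsto C'$, then $C=C'$.*

*Proof.* The matrix $P^\ell$ is the average of $M(s_1\cdots s_\ell)$ over all $g^\ell$ sequences from $\Gamma$. By (1), its entries are at most $k$. By (2), $(P_C)^\ell$ is the corresponding average of $M_C(s_1\cdots s_\ell)$.

If $C$ is persistent, the entries of $(P_C)^\ell$ sum to a number between $1$ and $kn^2$, for every $\ell\ge0$. So $P_C$ has spectral radius 1, and 1 is an eigenvalue by Perron–Frobenius. If instead a product of $h$ members of $\Gamma$ kills $C$, then the entries of $(P_C)^{h\ell}$ are at most $k(1-g^{-h})^\ell$. They tend to zero, so 1 is not an eigenvalue. This proves part 1.

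For part 2, suppose $C\ne C'$. Every entry of the submatrix $P_{C,C'}$ is at least $1/g$. The sum of the entries of $P^\ell$ is therefore at least

$$\sum_{i=0}^{\ell-1}\mathbf 1^{\mathsf T}(P_C)^i\,P_{C,C'}\,(P_{C'})^{\ell-1-i}\mathbf 1\ \ge\ \frac\ell g.$$

This exceeds $kn^2$ for large $\ell$, a contradiction. ∎

Define

$$G_D=\{p\in Q:\ p\leadsto q\text{ for some }q\text{ in a persistent accepting class}\}.$$

**Lemma 8.** *For every admissible $D$, there is a nonempty word $y_D$ such that every accepting path labelled $y_D^\omega$ starts in $G_D$.*

*Proof.* For each non-persistent class, take a product of members of $\Gamma$ that kills it. Let $y_D$ be the concatenation of these products and one nonempty word of $S_D$.

On an accepting path labelled $y_D^\omega$, consider the states reached after whole copies of $y_D$. Some state $q$ occurs infinitely often among them, so a positive power of $y_D$ labels an accepting loop at $q$. The class of $q$ is therefore accepting. It is not killed by that power, so it is persistent. The first state $p$ of the path satisfies $p\leadsto q$. ∎

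**Lemma 9.** *If $\mathcal A$ is not universal, there are an admissible $D$ and a word $x$ with $\delta(x)\cap G_D=\emptyset$.*

*Proof.* By (F1), some word $u_0v^\omega$ is rejected. Replacing $v$ by a positive power, assume that $v$ and $vv$ connect the same pairs of states. Put $u=u_0v$ and $X=\delta(u)$. Then $X=\delta(uv^j)$ for all $j\ge0$.

Let $V$ be the set of states at which $v$ labels a loop. Apply Lemma 6 to $T=(X\cap V)\times V$ to obtain $D$. Since $uv^\omega$ is rejected, every $v$-loop at a state of $X$ is quiet. Hence $v\in S_D$, and $D$ is admissible.

We make two observations.

- *Every $q\in X$ satisfies $p\leadsto q$ for some $p\in X\cap V$.* Take a path from $I$ to $q$ labelled $uv^n$. Its states after $u,uv,\dots,uv^n$ lie in $X$, and two of them coincide. The repeated state lies in $V$.
- *Every immortal class meets $V$.* The word $v^n$ labels a path from the class to itself. Its states after $v^0,\dots,v^n$ lie in the class, and again two coincide.

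Choose $y\in S_D$ that kills every class that is not immortal, and put $x=uy^n$.

Suppose that $q\in\delta(x)\cap G_D$. On a path from $I$ to $q$ labelled $x$, two of the states after $u,uy,\dots,uy^n$ coincide. The class $C$ of this state survives a positive power of $y$, so it is immortal. By the first observation and the definition of $G_D$,

$$p\leadsto C\leadsto q\leadsto C'$$

for some $p\in X\cap V$ and some persistent accepting class $C'$.

Lemma 7 gives $C=C'$. By the second observation there is $p'\in C\cap V$. Since $p\leadsto p'$ and $C$ is accepting, the pair $(p,p')\in T$ is $D$-feasible. This contradicts the choice of $D$. ∎

### 3.3 A linear criterion

Let $\alpha$ be the characteristic row vector of $I$. Add a coordinate $*$ to $Q$, and define

$$\beta(u)=(\alpha M(u),\,1)^{\otimes k}.$$

This row vector is indexed by $(Q\cup\{*\})^k$ and has dimension $N=(n+1)^k$. Let $\mathcal E_D$ be the following system in an unknown rational column vector $\zeta$:

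$$\zeta_{(*,\dots,*)}=1,\qquad \zeta=0\text{ outside }(G_D\cup\{*\})^k,\qquad \beta(u)\zeta=0\text{ for all }u\in\Sigma^*.$$

**Proposition 10.** *$\mathcal A$ is universal if and only if $\mathcal E_D$ is solvable for every admissible $D$.*

*Proof.* Given an admissible $D$, let $z_q\le k$ be the number of accepting paths from $q$ labelled $y_D^\omega$. By Lemma 8, the vector $z$ is supported on $G_D$. Thus

$$\zeta^D=\bigotimes_{i=1}^k\binom{-z/i}{1}$$

satisfies the first two conditions of $\mathcal E_D$. Moreover,

$$\beta(u)\zeta^D=\prod_{i=1}^k\left(1-\frac{\alpha M(u)z}{i}\right). \tag{3}$$

Here $\alpha M(u)z\in\{0,\dots,k\}$ is the number of accepting runs on $uy_D^\omega$. So (3) vanishes exactly when this word is accepted. If $\mathcal A$ is universal, $\zeta^D$ solves $\mathcal E_D$.

If $\mathcal A$ is not universal, take $D$ and $x$ from Lemma 9. The vector $\alpha M(x)$ vanishes on $G_D$. Every $\zeta$ satisfying the first two conditions therefore has $\beta(x)\zeta=1$, so $\mathcal E_D$ is unsolvable. ∎

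### 3.4 Implementation in NSPACE(log² n)

Enumerate all sets $D$ with $|D|\le d$. Each takes $O(\log^2 n)$ bits. We show how to test admissibility of $D$ and solvability of $\mathcal E_D$.

**Reachability data.** Form a labelled graph on $Q^{2|D|+1}$ in which all coordinates follow transitions of $\mathcal A$ on the same letter. Each pair of $D$ owns two coordinates, the first of which may use only non-accepting transitions. Let $h_q$ be the vertex that lists the pairs of $D$, followed by $q$.

A word labels a path from $h_p$ to $h_q$ exactly when it lies in $S_D$ and labels a path from $p$ to $q$ in $\mathcal A$. Vertices and distances take $O(\log^2 n)$ bits. Path guessing and (F2) therefore decide admissibility, the relation $\leadsto$, and which classes are accepting. They also compute distances in this graph.

**The matrices $M(s_{pq})$.** Define $s_{pq}$ as the label of the following path. Start at $h_p$ and repeatedly take the first edge, in a fixed order, that decreases the distance to $h_q$. Using the distance subroutine, we can generate this word letter by letter without storing it.

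For $j\le k$, verify $M(s_{pq})_{p'q'}\ge j$ by guessing $j$ pairwise distinct paths from $p'$ to $q'$ while the word is generated. By (1) and (F2), every entry of $M(s_{pq})$ is thus available in space $O(\log^2 n)$. Hence so are the entries of $P$. Lemma 7 and (F3) then decide persistence and membership in $G_D$.

**The linear system.** Put $\widehat M(a)=(M(a)\oplus(1))^{\otimes k}$, so that $\beta(ua)=\beta(u)\widehat M(a)$. The spaces $\operatorname{span}\{\beta(u):|u|\le j\}$ grow strictly until they stabilise. So only the equations with $|u|<N$ are needed. They are equivalent to $H\zeta=0$, where

$$H=\sum_{|u|<N}\beta(u)^{\mathsf T}\beta(u).$$

The entries of $H$ are the coordinates of

$$\sum_{j<N}\big(\beta(\varepsilon)\otimes\beta(\varepsilon)\big)\Big(\sum_{a\in\Sigma}\widehat M(a)\otimes\widehat M(a)\Big)^j.$$

Since $k$ is fixed, these matrices have polynomial dimension. By (F3), we can compute $H$ and decide solvability in space $O(\log^2 n)$.

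All intermediate data are recomputed on demand, and subroutines are nested to constant depth. Universality is therefore in $\mathrm{NSPACE}(\log^2 n)$. Lemma 5 gives the same bound for inclusion, and two inclusion tests decide equivalence. This proves the upper bounds of Theorem 1.

## 4. The lower bound

Let $r\ge2$ and $[r]=\{1,\dots,r\}$. Cut an infinite word over the four-letter alphabet $\{0,1\}^2$ into blocks of $r^2$ letters. The two tracks of block $t\ge0$ spell matrices $X_t,Y_t\in\mathbb F_2^{r\times r}$. Put $Y_{-1}=0$ and $Z_t=Y_{t-1}+X_t$, and define

$$\mathrm{Err}_r=\{w:\ Z_t\ne0\text{ for infinitely many }t\}.$$

The main step is to recognise this language unambiguously with $O(r)$ bits of memory, although each comparison involves $r^2$ bits.

**Theorem 11.** *$\mathrm{Err}_r$ is recognised by a UBA with $2^{O(r)}$ states, which can be constructed in space $O(r)$.*

### 4.1 Orders of linear tests

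**Lemma 12.** *There are linear forms $\lambda_{j,\ell}:\mathbb F_2^r\to\mathbb F_2$, for $j\in[r]$ and $\ell\in[6r]$, with the following property. For every $z\ne0$, all the numbers*

$$m_j(z)=\min\{\ell:\lambda_{j,\ell}(z)=1\}$$

*exist, and $\sum_{j=1}^r m_j(z)<7r$. The forms can be computed in space $O(r)$.*

*Proof.* We use the powering construction of Alon, Goldreich, Håstad and Peralta [1]. Let $\mathbb K$ be the field with $2^{16r}$ elements. Independently and uniformly choose $\xi\in\mathbb K$ and an $\mathbb F_2$-linear map $\eta:\mathbb K\to\mathbb F_2$. Let $e(j,\ell,h)\in\{0,\dots,6r^3-1\}$ be the lexicographic index of $(j,\ell,h)\in[r]\times[6r]\times[r]$. Define

$$f_{j,\ell}(z)=\sum_{h=1}^r z_h\,\xi^{e(j,\ell,h)},\qquad \lambda_{j,\ell}(z)=\eta(f_{j,\ell}(z)).$$

Fix $z\ne0$ and nonnegative integers $b_1,\dots,b_r$ with sum $6r$. Consider the $6r$ elements $f_{j,\ell}(z)$ with $\ell\le b_j$. Each nonempty sum of them is a nonzero polynomial in $\xi$ of degree less than $6r^3$. So they are linearly dependent over $\mathbb F_2$ with probability at most

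$$2^{6r}\cdot6r^3\cdot2^{-16r}\le2^{-6r}.$$

If they are independent, $\eta$ vanishes on all of them with probability $2^{-6r}$.

There are at most $2^r\binom{7r}{r}<39^r$ choices of $z$ and $(b_j)$, and $2(39/64)^r<1$. Hence there is a pair $(\xi,\eta)$ such that, for every such choice, some $\lambda_{j,\ell}(z)$ with $\ell\le b_j$ is nonzero.

Fix such a pair and a vector $z\ne0$. Let $c_j$ be the number of leading zeros of $\lambda_{j,1}(z),\dots,\lambda_{j,6r}(z)$. Then $\sum_jc_j<6r$, since otherwise we could choose $b_j\le c_j$ for all $j$. Thus each $m_j(z)=c_j+1$ exists, and their sum is less than $7r$.

An irreducible polynomial defining $\mathbb K$ and a pair $(\xi,\eta)$ take $O(r)$ bits. Suitable ones can be found and checked by exhaustive search in space $O(r)$. ∎

### 4.2 Observers

Write $X[j]$ for row $j$ of a matrix $X$. For $i\in[r]$ and a nonzero $z\in\mathbb F_2^r$, define the *sketch* $\sigma_{i,z}(X)$. It has $r$ parts:

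- part $i$ is the whole row $X[i]$;
- part $j\ne i$ is $\big(\lambda_{i,\ell}(X[j])\big)_{1\le\ell\le m_j(z)}$.

The sketch is linear in $X$ and has fewer than $8r$ bits. For $j\ne i$,

$$\text{part }j\text{ is nonzero}\iff X[j]\ne0\ \text{ and }\ m_i(X[j])\le m_j(z). \tag{4}$$

Let $z^i_t$ be the last nonzero vector among $Z_0[i],\dots,Z_{t-1}[i]$. If there is none, in particular if $t\le0$, let it be the all-ones vector.

The *observer* $O_i$ is a deterministic automaton. At the start of block $t$ it stores

$$\big(z^i_t,\ z^i_{t-1},\ \sigma_{i,z^i_{t-1}}(Y_{t-1})\big). \tag{5}$$

While reading the block, it accumulates $\sigma_{i,z^i_{t-1}}(X_t)$ and $\sigma_{i,z^i_t}(Y_t)$. By linearity, it then knows $\sigma_{i,z^i_{t-1}}(Z_t)$. This includes $Z_t[i]$, so it can update (5). On the last transition of the block, it *signals* every $j$ for which part $j$ of $\sigma_{i,z^i_{t-1}}(Z_t)$ is nonzero.

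Each observer has $2^{O(r)}$ states, and its transitions are computable in space $O(r)$.

Fix an infinite input word. Call $i$ *active* if $Z_t[i]\ne0$ for infinitely many $t$. Write $i\to j$ if $O_i$ signals $j$ infinitely often.

**Lemma 13.**

1. *We have $i\to i$ if and only if $i$ is active. If $i\to j$, then $j$ is active.*
2. *If $i\ne j$ are both active, then $i\to j$ or $j\to i$.*

*Proof.* Part 1 follows from the definition of the sketch. For part 2, put

$$a=\liminf_{t\to\infty,\ Z_t[i]\ne0}m_j(Z_t[i]),\qquad b=\liminf_{t\to\infty,\ Z_t[j]\ne0}m_i(Z_t[j]).$$

Both sequences take values in $[6r]$. By symmetry, assume $a\ge b$.

Since $i$ is active, $m_j(z^i_{t-1})\ge a$ for all large $t$. For infinitely many $t$, we have $Z_t[j]\ne0$ and $m_i(Z_t[j])=b\le a$. By (4), $O_i$ signals $j$ infinitely often. ∎

### 4.3 Electing one observer

Call $i$ *outranked* if $i\to l$ for some $l>i$. The *leader* is the least active index that is not outranked. By Lemma 13(1), the largest active index is not outranked. So a leader exists exactly when the input lies in $\mathrm{Err}_r$.

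**Lemma 14.** *Let $\Lambda_j=\{i:j\to i\}$. Then $j$ is the leader if and only if $\Lambda_j$ is nonempty with maximum $j$, and every $i\in\Lambda_j\setminus\{j\}$ is outranked.*

*Proof.* The first condition says exactly that $j$ is active and not outranked.

If $j$ is the leader, every $i\in\Lambda_j\setminus\{j\}$ is active and smaller than $j$, so it is outranked.

Conversely, assume both conditions, and let $i<j$ be active. By Lemma 13(2), either $j\to i$ or $i\to j$. In the first case $i$ is outranked by assumption. In the second it is outranked by definition. So $j$ is the leader. ∎

Running all observers in parallel would take about $r^2$ bits. We instead check one index at a time, by restarting its observer. A *test for $i$* is the following deterministic procedure, begun at a block boundary.

1. Start a fresh copy of $O_i$ in its initial state, and run it for one block.
2. Continue until the copy signals $i$ in some later block.
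3. Run it for one more block.
4. Continue until the copy signals some $l>i$ in a later block. The test then ends.

After step 1, the copy computes $Z_t[i]$ correctly, because part $i$ of a sketch does not depend on the parameter $z$. Suppose that step 2 finishes in block $t$. Then $Z_t[i]\ne0$, so the copy obtains the correct $z^i_{t+1}$. At the start of block $t+2$, its whole memory (5) agrees with that of the observer running from the beginning of the word. All signals in step 4 are therefore true signals of $O_i$.

If $i$ is active, step 2 always finishes. We conclude:

> **(T)** Let $i$ be active. If $i$ is outranked, every test for $i$ ends. Otherwise, no test for $i$ that starts sufficiently late ends.

*Proof of Theorem 11.* Take a nonempty set $\Lambda\subseteq[r]$, and let $j=\max\Lambda$. Consider the deterministic automaton that runs $O_j$ from the beginning. In parallel, it performs tests for the elements of $\Lambda\setminus\{j\}$, one at a time in cyclic order. It stores at most two observers, so it has $2^{O(r)}$ states. Impose these conditions:

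- $O_j$ signals indices outside $\Lambda$ only finitely often;
- $O_j$ signals each index in $\Lambda$ infinitely often;
- if $|\Lambda|>1$, infinitely many tests end.

By Lemma 4, they define a UBA $\mathcal U_\Lambda$ with $2^{O(r)}$ states.

The first two conditions say that $\Lambda_j=\Lambda$. They imply that all elements of $\Lambda$ are active. By (T), the third condition then says that every element of $\Lambda\setminus\{j\}$ is outranked. By Lemma 14, $\mathcal U_\Lambda$ accepts exactly when $j$ is the leader and $\Lambda_j=\Lambda$.

The languages of the $2^r-1$ automata $\mathcal U_\Lambda$ therefore partition $\mathrm{Err}_r$. Their disjoint union is the required UBA. Its states have $O(r)$-bit descriptions, and its transitions can be enumerated in space $O(r)$. ∎

### 4.4 The reduction

Let $\mathcal M$ be a nondeterministic Turing machine using $O(\log^2 n)$ cells of a binary work tape, initially all zero. Given an input of length $n$, choose $r=O(\log n)$ with $r\ge2$ such that $r^2$ cells suffice.

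Construct in logspace a Büchi automaton $\mathcal K$ over $\{0,1\}^2$. It stores the control state of $\mathcal M$, both head positions, and the position within the current block. It starts with the initial control state and head positions, and treats block $t$ as follows.

- If the control state is not accepting, $\mathcal K$ guesses a move of $\mathcal M$ that matches the current input symbol and stays within the tape bounds. It checks that $X_t$ has the required bit under the work head, and that $Y_t$ results from $X_t$ by the prescribed write. It then updates the control state and head positions.
- If the control state is accepting, $\mathcal K$ checks that $Y_t=0$ and returns to the initial control state and head positions. We call this a *reset block*.

The accepting transitions of $\mathcal K$ are the final transitions of reset blocks.

If $\mathcal M$ accepts, repeat an accepting computation followed by a reset block forever. The resulting word is in $L(\mathcal K)$ and has $Z_t=0$ for all $t$.

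Conversely, let $w\in L(\mathcal K)\setminus\mathrm{Err}_r$. Then $w$ has an accepting run of $\mathcal K$ with infinitely many reset blocks, and $X_t=Y_{t-1}$ for all large $t$. Two consecutive, sufficiently late reset blocks enclose a correct accepting computation from the initial configuration. Thus

$$\mathcal M\text{ does not accept its input}\iff L(\mathcal K)\subseteq\mathrm{Err}_r.$$

Since $r=O(\log n)$, Theorem 11 constructs a UBA for $\mathrm{Err}_r$ in logspace. Lemma 5 turns this inclusion into universality of a UBA over two letters. By (F2), universality is hard for $\mathrm{NSPACE}(\log^2 n)$.

Universality is a special case of both inclusion and equivalence. This completes the proof of Theorem 1. ∎

## 5. Consequences

*Proof of Corollary 2.* The time bound follows by searching the configuration graph, and the deterministic space bound follows from Savitch's theorem. The space hierarchy theorems give

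$$\mathrm{NL}\subsetneq\mathrm{NSPACE}(\log^2 n)\subsetneq\mathrm{PSPACE}.$$

The statements about NL, PSPACE and P now follow from completeness.

ETH [11] implies that 3-SAT on $m$ variables cannot be solved in time $2^{o(m)}$. Remove duplicate clauses from a formula and pad it to length at least $2^{\sqrt m}$. Satisfiability of such padded formulas is decidable in space $O(\log^2 n)$. Theorem 1 therefore reduces the formula, in time $2^{O(\sqrt m)}$, to a universality instance of size $2^{O(\sqrt m)}$. An $n^{o(\log n)}$-time algorithm would solve 3-SAT in time $2^{o(m)}$. ∎

*Proof of Theorem 3.* For the upper bound, we may assume that the language is nonempty and use the notation of Section 3. By Proposition 10, some admissible $D$ has an unsolvable system $\mathcal E_D$. The vector $\zeta^D$ satisfies its first two conditions, so $\beta(u)\zeta^D\ne0$ for some $u$ with $|u|<N=(n+1)^k$. By (3), the word $uy_D^\omega$ is rejected.

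It remains to choose $y_D$ short. Each word $s_{pq}$ of Section 3.4 has length at most $n^{2d+1}$, and so does a shortest nonempty word of $S_D$. By (1) and (2), all products of the matrices $M_C(s_{pq})$ have entries at most $k$, so (F4) applies. Each non-persistent class is thus killed by a product of at most $n^5$ members of $\Gamma$. In Lemma 8 we can therefore take

$$|y_D|\le(n^6+1)\,n^{2d+1}=n^{O(\log n)}.$$

For the lower bound, read $X_t$ and $Y_t$ as $r^2$-bit integers, least significant bit first. A deterministic automaton $\mathcal K_r$ with $O(r^2)$ states checks that $Y_t\equiv X_t+1\pmod{2^{r^2}}$ in every block.

The set $L(\mathcal K_r)\setminus\mathrm{Err}_r$ is nonempty, and each of its words eventually satisfies $X_{t+1}\equiv X_t+1\pmod{2^{r^2}}$. If such a word has eventual period $p$, then $pr^2$ is also an eventual period. Hence $X_{t+p}=X_t$ for large $t$, which forces $2^{r^2}\mid p$.

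Theorem 11 and Lemma 5 now give a non-universal UBA over two letters with $n\le2^{O(r)}$ states, all of whose rejected words $uv^\omega$ satisfy $|v|\ge2^{r^2}\ge n^{\Omega(\log n)}$. ∎

## References

1. N. Alon, O. Goldreich, J. Håstad, R. Peralta. Simple constructions of almost $k$-wise independent random variables. *Random Structures & Algorithms* 3, 1992.
2. C. Baier, S. Kiefer, J. Klein, D. Müller, J. Worrell. Markov chains and unambiguous automata. *J. Comput. Syst. Sci.* 136, 2023. arXiv:1605.00950.
3. C. Baier, S. Klüppelholz, T. Spork. Probabilistic model checking via families of deterministic and unambiguous finite automata. CONCUR 2026. Full version arXiv:2606.21976.
4. A. Borodin. On relating time and space to size and depth. *SIAM J. Comput.* 6, 1977.
5. N. Bousquet, C. Löding. Equivalence and inclusion problem for strongly unambiguous Büchi automata. LATA 2010.
6. J. R. Büchi. On a decision method in restricted second order arithmetic. *Logic, Methodology and Philosophy of Science*, 1962.
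7. S. A. Cook. A taxonomy of problems with fast parallel algorithms. *Information and Control* 64, 1985.
8. W. Feng, Y. Li, A. Turrini, M. Y. Vardi, L. Zhang. On the power of finite ambiguity in Büchi complementation. arXiv:2109.12828.
9. O. H. Ibarra, S. Moran, L. E. Rosier. A note on the parallel complexity of computing the rank of order $n$ matrices. *Inf. Process. Lett.* 11, 1980.
10. N. Immerman. Nondeterministic space is closed under complementation. *SIAM J. Comput.* 17, 1988.
11. R. Impagliazzo, R. Paturi. On the complexity of $k$-SAT. *J. Comput. Syst. Sci.* 62, 2001.
12. D. Isaak, C. Löding. Efficient inclusion testing for simple classes of unambiguous $\omega$-automata. *Inf. Process. Lett.* 112, 2012.
13. S. Kiefer, C. Mascle. On nonnegative integer matrices and short killing words. *SIAM J. Discrete Math.* 35, 2021. arXiv:1808.00940.
14. C. Löding, A. Pirogov. On finitely ambiguous Büchi automata. DLT 2018. arXiv:1809.09415.
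15. C. Pabbaraju. Optimal unambiguous DNFs and Alon–Saks–Seymour. arXiv:2608.02533, 2026.
16. A. Rabinovich. Complementation of finitely ambiguous Büchi automata. DLT 2018.
17. A. P. Sistla, M. Y. Vardi, P. Wolper. The complementation problem for Büchi automata with applications to temporal logic. *Theor. Comput. Sci.* 49, 1987.
18. R. E. Stearns, H. B. Hunt III. On the equivalence and containment problems for unambiguous regular expressions, regular grammars and finite automata. *SIAM J. Comput.* 14, 1985.
19. R. Szelepcsényi. The method of forced enumeration for nondeterministic automata. *Acta Informatica* 26, 1988.
20. M. Yannakakis. Expressing combinatorial optimization problems by linear programs. *J. Comput. Syst. Sci.* 43, 1991.
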